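\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\newcommand{\MLS}{\mathrm{MLS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\title{The sharp constant in marked length spectrum semi-rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed negatively curved surface. We show that if a Riemannian metric $g'$ lengthens every free homotopy class by a factor $c>4/\pi$, then some diffeomorphism $(M,g')\to(M,g)$ contracts every tangent vector. For every $g$, the constant $4/\pi$ is optimal. We also find the optimal constant for Lipschitz maps to hyperbolic $n$-manifolds, and we construct pairs of negatively curved metrics in dimension $n$ for which a factor of order $\sqrt n$ does not suffice.
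\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a closed, connected manifold of dimension $n\geq2$. The \emph{marked length spectrum} $\MLS_g$ of a Riemannian metric $g$ assigns to each non-trivial free homotopy class the least $g$-length of a curve in that class. In negative curvature it is conjectured to determine $g$ up to isometry \cite{BK}. This is known for surfaces \cite{Croke,Otal} and for nearby metrics \cite{GL}. An inequality between spectra also carries information. On a surface, $\MLS_{g'}\geq\MLS_g$ forces $g'$ to have at least the area of $g$. This was proved for negatively curved metrics in \cite{CD}, and the curvature assumption on $g'$ was recently removed in \cite{CS}.

Call a map $f:(M,g')\to(M,g)$ \emph{shrinking} if it is $1$-Lipschitz. A shrinking map homotopic to the identity gives $\MLS_{g'}\geq\MLS_g$, and the \emph{semi-rigidity} problem asks for a converse. Equivalently, one compares the maximal stretch $S=\sup\MLS_g/\MLS_{g'}$ with the least Lipschitz constant $L\geq S$ of a map homotopic to the identity. Thurston proved that $L=S$ for two hyperbolic surfaces \cite{Thurston}. Gu\'eritaud and Kassel \cite{GK} extended this to hyperbolic manifolds when $L>1$. Dai and Knieper \cite{DK} obtained it in variable curvature under a condition relating $L$ to the curvature bounds, and also discuss examples with $L>S$.

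Gogolev and Marshall Reber \cite{GMR} showed that the converse fails near every negatively curved metric $g$ on a closed orientable surface. They found $C^\infty$-small perturbations $g'$ with $\MLS_{g'}>(1+\epsilon)\MLS_g$, for some $\epsilon>0$, which admit no shrinking diffeomorphism. Our main result determines how large the factor $1+\epsilon$ can be when $g'$ ranges over all Riemannian metrics. With $dv$ denoting the uniform probability measure on a sphere, set
\[
\lambda_n=n\int_{S^{n-1}}|v_1|\,dv,\qquad\text{so that}\qquad \lambda_2=\frac4\pi,\quad\lambda_3=\frac32,\quad\lambda_n\sim\sqrt{\frac{2n}{\pi}}.
\]

\begin{theorem}\label{thm:sharp}
Let $(M,g)$ be a closed, connected, negatively curved $n$-manifold.
\begin{enumerate}[(a)]
\item Suppose that $n=2$ or that $g$ has constant curvature. If $g'$ is any Riemannian metric with $\MLS_{g'}\geq\lambda_n\MLS_g$, then there is a shrinking map $(M,g')\to(M,g)$ homotopic to the identity.
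\item If $n=2$ and $\MLS_{g'}\geq c\,\MLS_g$ for some $c>4/\pi$, then this map can be chosen to be a smooth diffeomorphism.
\item For every $c<\lambda_n$ there is a smooth Riemannian metric $g'$ with $\MLS_{g'}\geq c\,\MLS_g$ for which there is no surjective shrinking map $(M,g')\to(M,g)$.
\end{enumerate}
\end{theorem}

Thus $\sup_{g'}L/S$ equals $4/\pi$ for every negatively curved surface and $\lambda_n$ for every hyperbolic $n$-manifold. The construction in (c) does not control the curvature of $g'$. When both metrics are required to be negatively curved, there is still a definite gap on surfaces, and the gap is unbounded as the dimension grows.

\begin{theorem}\label{thm:gap}
In each of the following cases there is a closed $n$-manifold $M$ with smooth negatively curved metrics $g,g'$ such that $\MLS_{g'}\geq c\,\MLS_g$ and no shrinking map $(M,g')\to(M,g)$ is homotopic to the identity:
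\begin{enumerate}[(a)]
\item $n=2$ and $c<1/\sin1=1.188\ldots$;
\item $n\geq4$ and $c=c_0\sqrt n$, where $c_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

Finally, the perturbative theorem of \cite{GMR} holds in every dimension. The higher dimensional examples indicated there require a totally geodesic surface, and we need no such assumption.

\begin{theorem}\label{thm:perturb}
Let $(M,g)$ be a closed, connected, negatively curved manifold. There are $\phi\in C^\infty(M)$ and $\kappa>0$ such that, for all small $t>0$, the metric $g_t=e^{2t\phi}g$ satisfies $\MLS_{g_t}\geq(1+\kappa t)\MLS_g$ and there is no surjective shrinking map $(M,g_t)\to(M,g)$.
\end{theorem}

\begin{rem}
Two questions are not settled here.
\begin{enumerate}
\item For pairs of negatively curved metrics on surfaces, our results place $\sup L/S$ in the interval $[1/\sin1,\,4/\pi]\subset[1.188,\,1.274]$. We do not know its exact value.
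\item If $n\geq3$ and $g$ has variable curvature, we do not know whether $L/S$ is bounded in terms of $n$ alone.
\end{enumerate}
\end{rem}

We briefly describe the proof of Theorem \ref{thm:sharp}. A convex body in $\R^n$ with support function $h$ has a \emph{Steiner point} $n\int h(v)v\,dv$. This point depends $\lambda_n$-Lipschitz on the body, and $\lambda_n$ is the classical projection constant of Euclidean space \cite{Grunbaum}. The inequality between the spectra lets us attach a substitute for a support function to each point of the universal cover. In our curved setting, Steiner's formula then gives a vector field rather than a point. We show that this field is strongly monotone, and its unique zero defines the map. The closest earlier result we know is that of Lang, Pavlovi\'c and Schroeder \cite{LPS}, who extend Lipschitz maps into Hadamard surfaces at the cost of a factor $4\sqrt2$; see Remark \ref{rem:ext}.

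To obtain a diffeomorphism, we deform the harmonic map through critical points of energies which increasingly penalize large derivatives. For sharpness, we concentrate $g'$ on thin walls running in many directions, in the spirit of the wall systems of \cite{CS}, and rule out shrinking maps by a volume argument.

Section \ref{sec:prelim} collects four lemmas. Theorems \ref{thm:sharp}, \ref{thm:gap} and \ref{thm:perturb} are proved in Sections \ref{sec:sharp}, \ref{sec:gap} and \ref{sec:perturb}, respectively.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is the universal cover of $M$, $\Gamma$ is the deck group, and $d,d'$ are the distances on $X$ induced by $g,g'$. When $g$ is negatively curved, the maps homotopic to the identity are those with a $\Gamma$-equivariant lift to $X$. The letter $C$ denotes a constant which may change from line to line.

\begin{lemma}\label{lem:coarse}
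If $g$ is negatively curved and $\MLS_{g'}\geq c\,\MLS_g$ with $c>0$, then $c\,d\leq d'+C$ on $X\times X$.
\end{lemma}

\begin{proof}
By the specification property of the geodesic flow \cite{Bowen}, every geodesic segment is shadowed by a closed geodesic whose length exceeds that of the segment by a bounded amount. Hence for $p,q\in X$ there are $\gamma\in\Gamma$ and a point $z$ on its axis with $d(p,z),d(q,\gamma z)\leq C$. Since $d$ and $d'$ are bi-Lipschitz equivalent,
\[
c\,d(p,q)\leq c\,\MLS_g(\gamma)+C\leq d'(z,\gamma z)+C\leq d'(p,q)+C.\qedhere
\]
\end{proof}

Suppose that $g$ is as in Theorem \ref{thm:sharp}(a). For a unit vector $v\in T_xX$, the hypersurface $H_v=\exp_x(v^\perp)$ is totally geodesic. Let $b_v$ be the signed distance to $H_v$, positive on the side into which $v$ points. It is smooth jointly in $v$ and the point.

\begin{lemma}\label{lem:planes}
Let $v(s)$ be a parallel unit field along a unit speed geodesic $x(s)$, and let $a=\langle v,\dot x\rangle$. Then $a\,\frac{d}{ds}b_{v(s)}(p)\leq-a^2$ for every $p\in X$.
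\end{lemma}

\begin{proof}
Fix $s_0$, let $\exp_{x(s_0)}u$ be the point of $H_{v(s_0)}$ nearest to $p$, and extend $u$ to a parallel field $u(s)$. The geodesics $r\mapsto\exp_{x(s)}(ru(s))$ lie in $H_{v(s)}$. Their variation field $J$ at $s_0$ satisfies $J(0)=\dot x$ and $J'(0)=0$. The unit normal of $H_{v(s_0)}$ is parallel along the geodesic, and it is an eigenvector of the Jacobi operator. So the normal component $j$ of $J$ solves $j''=qj$ with $q\geq0$, $j(0)=a$ and $j'(0)=0$. It follows that $aj(1)\geq a^2$. By the first variation formula, $\frac{d}{ds}b_{v(s)}(p)=-j(1)$ at $s_0$.
\end{proof}

The last two lemmas are standard.

\begin{lemma}\label{lem:net}
Let $G$ be a finite graph with edge weights $w_e\geq0$, and let $\pi_1G$ act isometrically on a Hadamard manifold or a $\mathrm{CAT}(0)$ cone surface. Let $u$ be an equivariant map from $\tilde G$ which sends each edge to a geodesic segment of length $\ell_e$ avoiding the cone points, with $\ell_e>0$ if $w_e>0$. If the weighted sum of the outgoing unit tangent vectors vanishes at each vertex, then $u$ minimizes $\sum w_e\ell_e$ among equivariant maps.
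\end{lemma}

\begin{proof}
The sum is a convex function of the positions of the vertices, and $u$ is a critical point.
\end{proof}

\begin{lemma}\label{lem:smooth}
A flat cone metric with all cone angles at least $2\pi$, on a closed orientable surface of genus at least two, is a limit of smooth negatively curved metrics. The distances on $X$ satisfy $|d_t-d|\leq\epsilon_t(1+d)$ with $\epsilon_t\to0$, so the ratio of the marked length spectra tends to $1$ uniformly.
\end{lemma}

\begin{proof}
Write the metric as $e^{2u}h$ with $h$ hyperbolic. Then $1+\Delta u$ is a non-zero positive measure. If $u_t=e^{t\Delta}u$, the curvature $-e^{-2u_t}(1+\Delta u_t)$ of $e^{2u_t}h$ is negative. Away from the cone points $u_t\to u$ locally uniformly. By Jensen's inequality $e^{u_t}\leq e^{t\Delta}e^u$, so small discs about the cone points have uniformly small diameter. This gives the estimate on distances, and translation lengths are the limits of $d(x,\gamma^jx)/j$.
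\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{Outline of the Proof}

The theorem reduces to three claims. In each of them $g$ is negatively curved.

\begin{claim}\label{claim:map}
Let $g$ be as in Theorem \ref{thm:sharp}(a). If $\MLS_{g'}\geq c\,\MLS_g$ with $c>\lambda_n$, then there is a shrinking map homotopic to the identity.
\end{claim}

\begin{claim}\label{claim:diffeo}
Let $n=2$. If some map $(M,g')\to(M,g)$ homotopic to the identity has Lipschitz constant less than $1$, then so does some smooth diffeomorphism homotopic to the identity.
\end{claim}

\begin{claim}\label{claim:walls}
For every $\delta>0$ there are smooth metrics $g_k\leq Cg$, with $C$ independent of $k$, such that $\MLS_{g_k}\geq(\lambda_n-\delta)\MLS_g$ and every weak-$*$ limit in $L^\infty(M)$ of the functions $\tr\sqrt{g_k}$ is at most $n(1+\delta)$. Here $g_k$ is viewed as an endomorphism of $TM$ using $g$.
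\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For (a), apply Claim \ref{claim:map} to $t^2g'$ with $t\downarrow1$ and use the Arzel\`a--Ascoli theorem. For (b), apply it to $t^2g'$ with $t<1$ close to $1$, and then use Claim \ref{claim:diffeo}.

For (c), choose $\delta$ and $t<1/(1+\delta)$ with $t(\lambda_n-\delta)\geq c$. We show that $g'=t^2g_k$ works for some $k$. If not, there are surjective shrinking maps $f_k:(M,t^2g_k)\to(M,g)$ for all $k$. They are uniformly Lipschitz for $g$, so a subsequence converges uniformly to a surjective Lipschitz map $f$. After embedding $(M,g)$ isometrically in a Euclidean space, we have $Df_k\to Df$ weak-$*$.

Let $\|\cdot\|_1$ denote the sum of the singular values with respect to $g$, which is a norm. Since $f_k^*g\leq t^2g_k$, we have $\|Df_k\|_1\leq t\tr\sqrt{g_k}$. Lower semicontinuity gives $\|Df\|_1\leq nt(1+\delta)$ almost everywhere. By the inequality of arithmetic and geometric means, the Jacobian of $f$ is at most $t^n(1+\delta)^n<1$. The area formula now contradicts surjectivity.
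\end{proof}

\subsection{Construction of the Map}

\begin{proof}[Proof of Claim \ref{claim:map}]
Put $\rho=d'/\lambda_n$. By Lemma \ref{lem:coarse}, $d\leq\theta\rho+C$ with $\theta<1$. For $y\in X$ and a $g$-unit vector $v\in T_xX$, define
\[
w_y(v)=\sup_{p\in X}\big(b_v(p)-\rho(p,y)\big).
\]
We have $b_v(p)\leq d(x,y)+\theta\rho(p,y)+C$, so locally in $v$ the supremum may be taken over a fixed compact set. Hence $w_y$ is finite and continuous. Also $|w_y-w_{y'}|\leq\rho(y,y')$. The continuous vector fields
\[
V_y(x)=n\int_{S_xX}w_y(v)\,v\,dv
\]
therefore satisfy, for every unit vector $e\in T_xX$,
\begin{equation}\label{eq:lip}
|\langle V_y(x)-V_{y'}(x),e\rangle|\leq\lambda_n\,\rho(y,y')=d'(y,y').
\end{equation}

Let $e,e'$ be the initial and final velocities of the unit speed geodesic from $x$ to $x'$, and let $v\mapsto v'$ be parallel transport along it. If $\langle v,e\rangle\geq0$, Lemma \ref{lem:planes} gives $b_v\geq b_{v'}+d(x,x')\langle v,e\rangle$ everywhere, and the same inequality follows for $w_y(v)$ and $w_y(v')$. If $\langle v,e\rangle\leq0$, these inequalities are reversed. In both cases
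\[
\big(w_y(v)-w_y(v')\big)\langle v,e\rangle\geq d(x,x')\langle v,e\rangle^2.
\]
Since $n\int\langle v,e\rangle^2dv=1$, integration gives
\begin{equation}\label{eq:mono}
\langle V_y(x),e\rangle-\langle V_y(x'),e'\rangle\geq d(x,x').
\end{equation}

By \eqref{eq:mono}, $V_y$ points inward on large spheres, so it has a zero, and this zero is unique. Call it $f(y)$. The construction is natural, so $f$ is $\Gamma$-equivariant. Taking $x=f(y)$ and $x'=f(y')$ in \eqref{eq:mono} and using \eqref{eq:lip}, we obtain
\[
d(f(y),f(y'))\leq\langle V_{y'}(x')-V_y(x'),e'\rangle\leq d'(y,y').\qedhere
\]
\end{proof}

\begin{rem}\label{rem:ext}
Let $A$ be a bounded subset of a metric space $(Z,\rho)$, and let $f:A\to X$ be $1$-Lipschitz, where $X$ is any Hadamard surface or $\HH^n$. The same proof with $w_y(v)=\sup_{p\in A}(b_v(f(p))-\rho(p,y))$ gives a $\lambda_n$-Lipschitz extension of $f$ to $Z$. In particular, it replaces the factor $4\sqrt2$ of \cite{LPS} by $4/\pi$.
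\end{rem}

\subsection{Construction of the Diffeomorphism}

We now prove Claim \ref{claim:diffeo}. Schatten norms were used to study best Lipschitz maps in \cite{DU}, and continuity arguments for the injectivity of harmonic maps appear for instance in \cite{BH}. The main point for us is a uniform bound on the derivative.

After smoothing, we have a smooth map $f_*$ homotopic to the identity with $\|Df_*\|<1$. For a $2\times2$ matrix $B$, let $|B|$ be its Euclidean norm and let
\[
N(B)=\big(\tr(B^TB)^l\big)^{1/2l}=\max_{e_1,e_2\text{ orthonormal}}\big(|Be_1|^{2l}+|Be_2|^{2l}\big)^{1/2l}.
\]
Fix an integer $l$ and numbers $a_0<a_1<a_2<1$ with $N(Df_*)\leq a_0$. Choose a smooth function $\phi$ with $\phi=0$ on $[0,a_1]$, $0\leq\phi''\leq1$, and $\phi''=1$ on $[a_2,\infty)$. For $t\geq0$, put
\[
\Psi_t(B)=\tfrac12|B|^2+t\phi(N(B)),\qquad E_t(f)=\int_M\Psi_t(Df),\qquad T=1+t.
\]
Integrals and orthonormal frames on the domain refer to $g'$, and repeated indices are summed. We have $I+t\phi''(N)\,dN^2\leq D^2\Psi_t\leq CT\,I$.

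Let $f$ be a smooth critical point of $E_t$ homotopic to the identity. Write $B=Df$ and $\sigma=D\Psi_t(B)=BA$, where $A\geq I$ is a smooth symmetric field. The Euler--Lagrange equation is $\nabla_i\sigma_i=0$. Set
\[
e=\langle\nabla_k\sigma,\nabla_kB\rangle=D^2\Psi_t(\nabla_kB,\nabla_kB),\qquad\chi=(N(B)-a_2)_+,\qquad\Lambda=1+\sup|B|.
\]
Then $|\nabla B|^2\leq e$, $T|\nabla\chi|^2\leq Ce$ and $|\nabla\sigma|^2\leq CTe$. Below, $C$ is independent of $t$ and $f$.

\smallskip\noindent\emph{Step 1: integral bounds.}
Let $f_s$ be the geodesic homotopy from $f$ to $f_*$. Norms of Jacobi fields are convex, so $|Df_s|$ and $N(Df_s)$ are convex in $s$. Hence
\[
0=\frac{d}{ds}\Big|_{s=0}E_t(f_s)\leq\int|B|(C-|B|)+t\phi'(N)(a_0-N).
\]
Since $N\geq a_1>a_0$ wherever $\phi'(N)\neq0$, this gives
\begin{equation}\label{eq:L1}
\int\langle\sigma,B\rangle=\int|B|^2+t\phi'(N)N\leq C,\qquad\text{and so}\qquad\int\chi\leq C/T.
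\end{equation}
For a local section $P$ of $T^*M\otimes f^*TM$, let $Z_i=\langle\nabla_k\sigma_i,B_k-P_k\rangle$. Using $\nabla_iB_k=\nabla_kB_i$ and $\nabla_i\sigma_i=0$, and commuting derivatives, we find
\begin{equation}\label{eq:bochner}
\dv Z=e-\langle\nabla_k\sigma_i,\nabla_iP_k\rangle+\langle R^g(B_i,B_k)\sigma_i+K_{g'}\sigma_k,\,B_k-P_k\rangle.
\end{equation}
In a frame diagonalizing $A$, one sees that $\langle R^g(B_i,B_k)\sigma_i,B_k\rangle=-K_g(\det B)^2\tr A\geq0$. Integrating \eqref{eq:bochner} with $P=0$ and using \eqref{eq:L1}, we get
\begin{equation}\label{eq:L2}
\int e\leq C,\qquad\int|\nabla\chi|^2\leq C/T.
\end{equation}

\smallskip\noindent\emph{Step 2: decay on small discs.}
This is a form of Widman's hole-filling argument \cite{Widman}. Fix a small $r_0\leq1$ depending only on $g'$. Let $D_r$, $r\leq r_0$, be the geodesic discs about a point $y$, and let $I(r)=\int_{D_r}e$. Trivialize $T^*M\otimes f^*TM$ by radial parallel transport. Its curvature, and hence its connection form, is bounded by $C\Lambda^2$. Let $P$ be the constant section equal to the mean of $B$ on $\partial D_r$. Then $|P|\leq\Lambda$ and $|\nabla P|\leq C\Lambda^3$, so \eqref{eq:bochner} gives $\dv Z\geq e/2-CT\Lambda^6$. Wirtinger's inequality gives $\int_{\partial D_r}|B-P|^2\leq Cr^2(I'+\Lambda^6r)$. By the divergence theorem and the Cauchy--Schwarz inequality,
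\[
I\leq2\int_{\partial D_r}|Z|+CT\Lambda^6r^2\leq C_1\sqrt T\,rI'+CT\Lambda^6r^2,
\]
where we may take $C_1\geq1$. With $\alpha=1/(C_1\sqrt T)$, this says that $(r^{-\alpha}I)'\geq-CT\Lambda^6r^{1-\alpha}$. Integrating from $r$ to $r_0$ and using \eqref{eq:L2}, we obtain
\begin{equation}\label{eq:decay}
I(r)\leq CT\Lambda^6r^\alpha.
\end{equation}

\smallskip\noindent\emph{Step 3: the uniform bound.}
Let $m(r)$ be the angular mean of $\chi$ on $\partial D_r$. For $r<r'$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:means}
|m(r)-m(r')|^2\leq C\log(r'/r)\int_{D_{r'}}|\nabla\chi|^2.
\end{equation}
Summing over dyadic radii and using \eqref{eq:decay}, we get $|\chi(y)-m(r)|\leq CT\Lambda^3r^{\alpha/2}$. Take $r=r_0(2T\Lambda)^{-6/\alpha}$, so that this is at most $C/T$. By \eqref{eq:L1}, there is $r'\in[r_0/2,r_0]$ with $m(r')\leq C/T$. Applying \eqref{eq:means} and \eqref{eq:L2} to these two radii yields
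\[
\sup\chi\leq C\,T^{-1/4}\sqrt{\log(2T\Lambda)}.
\]
Since $\Lambda\leq C(1+\sup\chi)$, it follows first that $\Lambda\leq C$, and then that $\sup\chi\to0$ as $t\to\infty$. In particular, $\|Df\|\leq a_2+\sup\chi<1$ when $t$ is large. For $t$ in a bounded interval, \eqref{eq:decay} and Morrey's lemma bound $Df$ in a H\"older norm, and Schauder estimates then bound all higher derivatives.

\smallskip\noindent\emph{Step 4: continuation.}
It remains to show that, for every $t\geq0$, some diffeomorphism homotopic to the identity is critical for $E_t$. For $t=0$, the harmonic map homotopic to the identity exists \cite{ES} and is a diffeomorphism, because the target is a closed negatively curved surface \cite{Sampson,SY}. (In the non-orientable case, apply the latter result on the orientation cover.)

The set of such $t$ is open by the implicit function theorem. Indeed, the linearized equation is self-adjoint and elliptic, and its quadratic form
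\[
\int D^2\Psi_t(\nabla W,\nabla W)-\langle R^g(W,B_i)\sigma_i,W\rangle
\]
is positive definite, since $K_g<0$ and $B$ is invertible.

To see that the set is closed, let critical diffeomorphisms $f_j$ correspond to $t_j\to t$. By Step 3 we may assume that they converge smoothly to a critical point $f$. Lift to $X$, and suppose that $Df$ is singular at $y$. Choose a unit vector $v$ at $f(y)$ orthogonal to the image of $D_yf$, and put $u=b_v\circ f$. Then $u$ and $du$ vanish at $y$, and $u\not\equiv0$ because $f$ is onto. Since $\Hess b_v$ vanishes on $H_v$,
\[
\dv(A\nabla u)=\Hess b_v(B_i,\sigma_i)=qu
\]
for a smooth function $q$. By unique continuation \cite{HW}, $u$ vanishes at $y$ to a finite order $\nu\geq2$, and its leading Taylor polynomial is harmonic after a linear change of coordinates. Thus $y$ is an isolated zero of $du$ of index $1-\nu\neq0$. For large $j$, the form $d(b_v\circ f_j)$ must then vanish near $y$. This is impossible, since $f_j$ is a diffeomorphism and $db_v\neq0$. So $f$ is a covering map homotopic to the identity, and hence a diffeomorphism. This proves Claim \ref{claim:diffeo}.\qed

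\subsection{Construction of the Metrics}

\begin{proof}[Proof of Claim \ref{claim:walls}]
Fix a small $\epsilon>0$, and embed $(M,g)$ isometrically in some $\R^N$ by Nash's theorem. Let $\xi_1,\xi_2,\ldots$ be independent standard Gaussian vectors in $\R^N$, and let $\mu_j$ be the expected norm of a standard Gaussian vector in $\R^j$. Then $\mu_1/\mu_n=\lambda_n/n$. Put $h_j(x)=\frac{n}{m\mu_n}\langle x,\xi_j\rangle$ for $1\leq j\leq m$. The law of large numbers holds uniformly over unit vectors and over $n$-planes, by compactness. So for large $m$ we may assume that
\[
\sum_j|h_j(u)|\geq(\lambda_n-\epsilon)|u|\quad\text{on }\R^N,\qquad\sum_j|dh_j|_g\leq n(1+\epsilon)\quad\text{on }M.
\]
By Sard's theorem, we may also assume that every non-trivial integer combination of the $h_j$ is a Morse function on $M$. Such a function pushes the volume forward to an absolutely continuous measure. The Riemann--Lebesgue lemma therefore shows that, for every continuous $\Phi$ on $\R^m/\Z^m$, the functions $\Phi(kh_1,\ldots,kh_m)$ converge weak-$*$ to the mean of $\Phi$ as $k\to\infty$.

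Let $a\geq0$ be a smooth function on $\R/\Z$ with mean one, supported in an interval of length $\epsilon/m$. Write $a_j=a(kh_j)$, and define
\[
g_k=\Big(\sum_ia_i\Big)\Big(\sum_ja_j\,dh_j^2\Big)+\epsilon^2g.
\]
Clearly $g_k\leq Cg$. The function $\tr\sqrt{\cdot}$ is subadditive on positive semidefinite forms, so
\[
\tr\sqrt{g_k}\leq n\epsilon+\sum_j\Big(a_j+\sum_{i\neq j}\sqrt{a_ia_j}\Big)|dh_j|_g.
\]
The mean of $\sqrt a$ is at most $\sqrt{\epsilon/m}$. Hence every weak-$*$ limit of the left side is at most $n\epsilon+n(1+\epsilon)^2$.

By the Cauchy--Schwarz inequality, $|v|_{g_k}\geq\sum_ja_j|dh_j(v)|$. Thus a path from $x$ to $x'$ has $g_k$-length at least
\[
\sum_j\Big|\int_{h_j(x)}^{h_j(x')}a(ks)\,ds\Big|\geq(\lambda_n-\epsilon)|x-x'|-\frac mk.
\]
Choose $r$ less than the injectivity radius of $g$, and so small that $|x-x'|\geq(1-\epsilon)r$ for points at $g$-distance $r$. Traverse a non-contractible closed curve $\gamma$ a total of $p$ times. Cut the resulting loop into $Q$ consecutive arcs, each ending when it first reaches $g$-distance $r$ from its starting point, and a remainder. Straightening these pieces gives $p\,\MLS_g(\gamma)\leq(Q+1)r$. On the other hand,
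\[
p\,\ell_{g_k}(\gamma)\geq Q\big((\lambda_n-\epsilon)(1-\epsilon)r-m/k\big).
\]
Letting $p\to\infty$, we get $\MLS_{g_k}\geq(\lambda_n-\delta)\MLS_g$ for small $\epsilon$ and all large $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

In both parts, the obstruction to a shrinking map is a graph to which Lemma \ref{lem:net} applies.

\subsection{Construction on Surfaces}

We prove (a). It suffices to construct flat cone metrics with cone angles at least $2\pi$ for which $L\geq1$ and $S$ is at most a number arbitrarily close to $\sin1$. Indeed, we can then scale the domain down slightly and smooth both metrics by Lemma \ref{lem:smooth}. Shrinking maps for the smoothed metrics would subconverge to a shrinking map for the cone metrics.

Let $\Delta$ be a Euclidean isosceles triangle with a small apex angle $\beta$ and height $\tan1$. Mark the point on its axis at distance $1$ from the apex. For large $p$, take a closed orientable surface tiled by the chambers of the $(p,p,p)$ reflection group, and replace the chambers by copies of $\Delta$, glued by reflections. There are $2p$ triangles around each vertex, so the resulting metric $g$ has cone angles at least $2\pi$.

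The perpendiculars from the marked points to the sides form the trivalent dual graph $G$. Its \emph{short} edges cross legs and have length $2\sin(\beta/2)$. Its \emph{long} edges cross bases and have length $2r$, where $r=\tan1-1$. Define $g'$ by keeping these lengths and replacing each face of $G$ with an equiangular Euclidean $2p$-gon. This is possible because the side lengths of a face are constant or alternate. The cone angles of $g'$ are $3(\pi-\pi/p)>2\pi$.

Weight each edge of $G$ by the length of the side it crosses. The unit normals of a triangle, weighted by its side lengths, sum to zero. Lemma \ref{lem:net} therefore gives $L\geq1$.

To estimate $S$, consider a path without backtracking in the preimage of $G$ in $X$. Between the midpoints of two successive long edges, it runs along $j$ short edges around one apex, and has length $2r+2j\sin(\beta/2)$. Both midpoints are at distance $\tan1$ from that apex. With $\alpha=j\beta/2$, their $g$-distance is thus at most
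\[
2\tan1\cdot\sin\big(\min(\alpha,\pi/2)\big)\leq2\tan1\cdot\big(\sin1+(\alpha-1)\cos1\big)=\sin1\cdot(2r+j\beta),
\]
by concavity. The initial and final parts of the path each stay in the star of an apex. So the endpoints of any path of length $\ell$ in the graph have $g$-distance at most $s\ell+C$, where $s=\sin1\cdot\frac{\beta/2}{\sin(\beta/2)}$ and $C$ is independent of $p$.

A $g'$-geodesic between two points of the graph is a concatenation of chords of faces. Fix $\epsilon>0$. If $p$ is large, a chord of length at most $1/\epsilon$ can be replaced by an arc of the boundary of the face which is at most $1+\epsilon$ times as long. There are at most $\epsilon d'$ longer chords, and the endpoints of each have $g$-distance at most $C$. Hence $d\leq(s(1+\epsilon)+2C\epsilon)d'+C$ for points of the graph, and $S\leq s(1+\epsilon)+2C\epsilon$. Taking $\beta$ and $\epsilon$ small proves (a).\qed

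\subsection{Construction in High Dimensions}

We prove (b) by changing a hyperbolic metric inside a wide tube, a technique which goes back to \cite{GT,FJ}. Let $k=n-2$. In this subsection $C$ denotes an absolute constant.

\begin{claim}\label{claim:graph}
There are a finite, connected, $4$-regular graph $G$ and an antisymmetric function $\omega$ from its oriented edges to $\R^k$ such that:
\begin{enumerate}[(i)]
\item the sum of $\omega$ over the edges leaving any vertex is zero;
\item the average of $|\omega(e)|^2$ is at least $1/4$;
\item the sum of $\omega$ along any closed path of length $\ell$ has norm at most $4\ell/\sqrt k$.
\end{enumerate}
\end{claim}

\begin{proof}
For every $q$ there is a connected $4$-regular graph of girth at least $q$ with $V\leq C3^q$ vertices \cite{ErdosSachs}. Assign independent centered Gaussian vectors of covariance $I/k$ to its $2V$ edges. Let $\omega$ be the orthogonal projection of this assignment to the subspace defined by (i), which has dimension $k(V+1)$. Then (ii) holds with probability tending to one as $q\to\infty$.

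The projection does not change sums along closed paths, and it is enough to check (iii) on simple cycles. For a standard Gaussian $\xi\in\R^k$, the expectation of $e^{|\xi|^2/4}$ is $2^{k/2}$. So a given simple cycle of length $\ell$ violates (iii) with probability at most $2^{k/2}e^{-4\ell}$. There are at most $V4^\ell$ such cycles, and $\sum_{\ell\geq q}V4^\ell2^{k/2}e^{-4\ell}\to0$ as $q\to\infty$.
\end{proof}

\noindent\emph{Step 1: the tube.}
Let $\Gamma_n$ be the level three congruence subgroup of $SO_0(-\sqrt2x_0^2+x_1^2+\cdots+x_n^2;\Z[\sqrt2])$. It is torsion-free and cocompact, and it contains $\Gamma_2$. Geometrically finite subgroups of $\Gamma_n$ are separable \cite{BHW}. Consequently, if $\Pi<\Gamma_2$ has finite index and $(\Sigma,h)=\HH^2/\Pi$, then a tube of any prescribed radius about $\Sigma$ in $\HH^n/\Pi$ embeds in a finite cover of $\HH^n/\Gamma_n$. We write
\[
\HH^n/\Pi=\HH^k\times\Sigma,\qquad g_0=g_{\HH^k}+\cosh^2(r)\,h,
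\]
where $r$ is the distance from a base point $o\in\HH^k$.

In the fixed surface $\Sigma_0=\HH^2/\Gamma_2$, choose two disjoint annuli and an embedded rose $G_0$ with two petals, each crossing one annulus once and missing the other. Collapsing the annuli onto the petals, and the rest of $\Sigma_0$ to the vertex, gives a map $\Sigma_0\to G_0$. Like every $4$-regular graph, $G$ covers $G_0$. Let $\Sigma\to\Sigma_0$ be the pulled back cover. Then $G\subset\Sigma$, and each edge $e$ has $h$-length at most $C$ and crosses its own annulus.

Let $\alpha_e$ be a closed $1$-form supported in this annulus with integral one along $e$, and put $\theta=\sum_e\omega(e)\alpha_e$. A path of $h$-length $\ell$ crosses at most $C\ell$ annuli completely. By (iii), along such a path
\begin{equation}\label{eq:theta}
\Big|\int\theta\Big|\leq C\ell/\sqrt k+C',
\end{equation}
where $C'\geq1$ depends only on $G$ and $\omega$.

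\smallskip\noindent\emph{Step 2: a twisted metric on the tube.}
Identify $\R^k=T_o\HH^k$ with the infinitesimal translations through $o$. For small $\eta>0$ and $0\leq\tau\leq1$, define metrics on $\HH^k\times\Sigma$ by
\[
g_\tau=|dz+\tau\eta\,\theta\cdot z|^2_{\HH^k}+\eta^{4\tau}\cosh^2(r)\,h.
\]
The $\alpha_e$ are closed and have disjoint supports, so $\eta\theta$ is a flat connection. Solve $\Phi^{-1}d\Phi=\eta\theta$ for $\Phi:\tilde\Sigma\to\mathrm{Isom}(\HH^k)$, and put $\sigma(s)=\Phi(s)o$. The map $(z,s)\mapsto(\Phi(s)z,s)$ identifies the lift of $g_1$ with
\begin{equation}\label{eq:twist}
g_{\HH^k}+e^{2\psi}h,\qquad e^{\psi(z,s)}=\eta^2\cosh d(z,\sigma(s)),
\end{equation}
where $\Pi$ acts on $\HH^k$ by the holonomy.

We check that $g_1$ is negatively curved. In the hyperboloid model, $\cosh d(z,\sigma(s))=-\langle z,\sigma(s)\rangle$. This shows that $\Hess_ze^\psi=e^\psi g_{\HH^k}$, and that $\Delta_h\psi$ and the mixed derivatives $\partial_z\partial_s\psi$ are $O(\eta)$, uniformly in $(z,s)$. The $\HH^k$ leaves of \eqref{eq:twist} are totally geodesic, and the $\tilde\Sigma$ leaves are umbilic with flat normal bundle. The Gauss, Codazzi and Ricci equations give the curvature form on
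\[
\big(\Lambda^2T\HH^k\oplus(T\HH^k\otimes T\tilde\Sigma)\big)\oplus\Lambda^2T\tilde\Sigma.
\]
It is $-I$ on the first summand and $-e^{-2\psi}(1+\Delta_h\psi)-|\nabla_z\psi|^2$ on the second. The off-diagonal entries are zero or of the form $\pm e^{-\psi}\partial_z\partial_s\psi$. So the form is negative definite for small $\eta$.

Let $\ell_0=C'\sqrt k$, and consider a path of $h$-length at most $\ell_0$ from $s$ to $s'$. By \eqref{eq:theta},
\[
d(\sigma(s),\sigma(s'))\leq\eta\Big|\int\theta\Big|+O(\eta^2)\leq C\eta\ell_0/\sqrt k
\]
for small $\eta$. In the coordinates \eqref{eq:twist}, join $(\sigma(s),s)$ to $(\sigma(s'),s')$ by moving first in $\HH^k$ and then along the path. The second part has length at most $2\eta^2\ell_0$. Cutting longer paths into pieces, we can fix $\eta$ so small that
\begin{equation}\label{eq:short}
\parbox{0.85\textwidth}{every path of $h$-length $\ell$ in $\Sigma=\{r=0\}$ is homotopic, with fixed endpoints and within $\{r\leq1\}$, to a path of $g_1$-length at most $C\eta\ell/\sqrt k+1$.}
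\end{equation}

The map $\sigma$ sends an edge $e$ of $\tilde G$ onto a geodesic segment of length $\eta|\omega(e)|$. By (i), Lemma \ref{lem:net} applies with weights $|\omega(e)|$. Since $\sum|\omega(e)|^2/\sum|\omega(e)|\geq1/2$ by (ii), we conclude that
\begin{equation}\label{eq:long}
\text{every equivariant map }\tilde G\to\HH^k\text{ gives some edge a length of at least }\eta/2.
\end{equation}

\smallskip\noindent\emph{Step 3: the metric $g$.}
Use the ball model of $\HH^k$, and let $x=(1-|z|^2)/2$. Killing fields extend smoothly to the closed ball and are tangent to its boundary. Hence the metrics $x^2g_\tau$ extend to a smooth family on the product of the closed ball with $\Sigma$, and $|dx|=1$ on the boundary. By the formula for a conformal change of metric, as $r\to\infty$ the sectional curvatures of $g_\tau$ tend to $-1$ and the principal curvatures of the level sets of $r$ tend to $1$, uniformly in $\tau$.

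Replace the parameter $\tau$ by a cutoff $\zeta(r/R)$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. On balls of unit size, the result is $O(1/R)$-close in $C^2$ to one of the $g_\tau$. For large $R$ we thus get a negatively curved metric which equals $g_1$ on $\{r\leq R\}$ and $g_0$ on $\{r\geq2R\}$, and for which $\{r\leq R\}$ has convex boundary. On any closed hyperbolic manifold $(M,g_0)$ containing the tube $\{r\leq2R+1\}$, it extends by $g_0$ to a negatively curved metric $g\leq K^2g_0$, with $K$ independent of $M$.

\smallskip\noindent\emph{Step 4: the metric $g'$.}
Choose an absolute constant $0<\kappa<1$ so that the edges of $G$ have $h$-length at most $1/(4\kappa)$, and let $Q=\sqrt k\,(K+1)$. Choose $W\geq R$ and a non-decreasing function $\phi$ with $e^\phi=\kappa\eta$ on $[0,1]$ and $e^\phi=Q$ on $[W,\infty)$. Taking $W$ large, we can make $\phi'$ and $\phi''$ so small that $g'=e^{2\phi(r)}g_0$ is negatively curved. Now use Step 1 to choose $M$ containing the tube of radius $2W+3$, and put $g'=Q^2g_0$ outside the tube.

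Suppose that a shrinking map is homotopic to the identity, and restrict its equivariant lift to $\tilde G$. The lift of $\{r\leq R\}$ containing $\tilde G$ is convex in $(X,g)$. Compose with the nearest point projection to this set, and then with the projection to $\HH^k$ in \eqref{eq:twist}. Both projections are equivariant and $1$-Lipschitz. The edges of $G$ have $g'$-length at most $\eta/4$, so this contradicts \eqref{eq:long}.

Finally we compare the spectra. Let $F:M\to M$ be the radial map $r\mapsto\max(0,2(r-W-1))$ on $\{r\leq2W+2\}$, extended by the identity. It is homotopic to the identity and $2$-Lipschitz for $g_0$. An arc of $g'$-length $\ell$ in $\{r\leq W+1\}$ is mapped to a path in $\Sigma$ of $h$-length at most $\ell/(\kappa\eta)$. By \eqref{eq:short}, this path can be shortened to $g$-length at most $C\ell/\sqrt k+1$. An arc of $g'$-length $\ell$ in $\{r\geq W\}$ is mapped to a path of $g$-length at most $2K\ell/Q\leq2\ell/\sqrt k$.

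If a closed curve stays in $\{r\leq W+1\}$, apply the first estimate to its iterates to remove the additive constant. Otherwise, apply the first estimate to its maximal arcs in $\{r<W+1\}$ which meet $\{r\leq W\}$, and the second to the rest. Each of these maximal arcs has $g'$-length at least $Q\geq\sqrt k$, which absorbs the additive constant. In both cases $\MLS_g\leq C\,\MLS_{g'}/\sqrt k$. Since $k\geq n/2$, this proves (b).\qed

\section{Proof of Theorem \ref{thm:perturb}}\label{sec:perturb}

As in \cite{GMR}, the obstruction is a pair of loops with a common base point. We choose the loops so that their length measure cannot be approximated by closed geodesics, and obtain the perturbation by duality. Let $\mathcal K$ be the compact convex set of projections to $M$ of probability measures invariant under the geodesic flow of $g$.

Choose non-trivial $a,b\in\Gamma$ with disjoint axes, and write $d_a(x)=d(x,ax)$. The function $d_a$ is smooth, and its critical set is the axis of $a$. For $0<s<1$, the proper function $F_s=(1-s)d_a+sd_b$ has a minimum point $x_s$. There $(1-s)\nabla d_a=-s\nabla d_b$, and the two gradients cannot both vanish. So $x_s$ lies on neither axis, and it determines $s$.

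If $\ell$ is the axis of an element of $\Gamma$ and is not the axis of $a$, then $\ell\cap a^{-1}\ell$ has at most one point. There are countably many axes, so we can fix $s$ such that, for $x=x_s$, the segment $[x,ax]$ lies on no axis. Let $\alpha,\beta$ be the loops in $M$ covered by $[x,ax]$ and $[x,bx]$. Let $\nu$ be the probability measure obtained by normalizing $1-s$ times arclength on $\alpha$ plus $s$ times arclength on $\beta$.

\begin{claim}
The measure $\nu$ does not belong to $\mathcal K$.
\end{claim}

\begin{proof}
Suppose that $\nu$ is the projection of an invariant measure. Every orbit in the support of that measure projects into $\alpha\cup\beta$. Transverse intersections are isolated, so the orbit is tangent to $\alpha$ or $\beta$ at all but countably many times. The unit vectors tangent to these loops form finitely many orbit segments of finite length. Hence the orbit is periodic, and there are only finitely many such orbits. Their projections cover $\alpha$, so $\alpha$ shares an arc with a closed geodesic. This contradicts the choice of $s$.
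\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perturb}]
By the Hahn--Banach theorem, there are a smooth function $\phi$ and $\kappa>0$ with $\int\phi\,d\nu<0$ and $\int\phi\,d\mu>2\kappa$ for all $\mu\in\mathcal K$.

For small $t$, the average of $\phi$ with respect to $g$-arclength along every closed $g_t$-geodesic exceeds $\kappa$. Otherwise, since the geodesic vector fields converge as $t\to0$, a limit of measures on such geodesics would give $\mu\in\mathcal K$ with $\int\phi\,d\mu\leq\kappa$. As $e^{t\phi}\geq1+t\phi$, we conclude that $\MLS_{g_t}\geq(1+\kappa t)\MLS_g$.

If $f$ is the equivariant lift of a shrinking map homotopic to the identity, then for small $t>0$
\[
F_s(f(x))\leq(1-s)\ell_{g_t}(\alpha)+s\,\ell_{g_t}(\beta)=F_s(x)\int e^{t\phi}\,d\nu<F_s(x).
\]
This contradicts the minimality of $x$. Finally, suppose that surjective shrinking maps $f_t$ exist for a sequence $t\to0$. A subsequence converges uniformly to a surjective $1$-Lipschitz self-map $\iota$ of the compact space $(M,g)$, and such a map is an isometry. For small $t$ in the subsequence, $\iota^{-1}\circ f_t$ is then shrinking and homotopic to the identity, which we have just excluded.
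\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometries of pinched Hadamard surfaces are injective}, arXiv:2012.08307.
\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
\bibitem{Bowen} R. Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. 94 (1972).
\bibitem{BK} K. Burns and A. Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985).
\bibitem{CS} M. Cossarini and S. Sabourau, \emph{Marked length spectrum and area of surfaces with Anosov geodesic flow}, arXiv:2610.32489.
\bibitem{Croke} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990).
\bibitem{CD} C. Croke and N. Dairbekov, \emph{Lengths and volumes in Riemannian manifolds}, Duke Math. J. 125 (2004).
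\bibitem{DK} X. Dai and G. Knieper, \emph{Maximal stretch and Lipschitz maps on Riemannian manifolds of negative curvature}, arXiv:2507.02617.
\bibitem{DU} G. Daskalopoulos and K. Uhlenbeck, \emph{Analytic properties of stretch maps and geodesic laminations}, arXiv:2205.08250.
\bibitem{ES} J. Eells and J. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).
\bibitem{ErdosSachs} P. Erd\H{o}s and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg 12 (1963).
\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).
\bibitem{GMR} A. Gogolev and J. Marshall Reber, \emph{A counterexample to marked length spectrum semi-rigidity}, Groups Geom. Dyn. (2025), doi:10.4171/GGD/853.
\bibitem{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).
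\bibitem{Grunbaum} B. Gr\"unbaum, \emph{Projection constants}, Trans. Amer. Math. Soc. 95 (1960).
\bibitem{GK} F. Gu\'eritaud and F. Kassel, \emph{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol. 21 (2017).
\bibitem{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019).
\bibitem{HW} P. Hartman and A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).
\bibitem{LPS} U. Lang, B. Pavlovi\'c and V. Schroeder, \emph{Extensions of Lipschitz maps into Hadamard spaces}, Geom. Funct. Anal. 10 (2000).
\bibitem{Otal} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).
\bibitem{Sampson} J. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
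\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978).
\bibitem{Thurston} W. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.
\bibitem{Widman} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).
\end{thebibliography}

\end{document}
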